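# Stable equilibria of repulsive-attractive particle systems converge to the ground state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ particles in $\mathbb R^d$, $d\ge2$, interacting through $|x|^a/a-|x|^b/b$ with $-d<b<2\le a\le4$. We prove that every stable equilibrium is close to the minimizer of the continuum energy when $N$ is large. Hence almost every trajectory of the gradient flow ends near this minimizer. The proof rests on a rigidity theorem: the minimizer is the only nonatomic steady state whose second variation is non-negative. In particular, local minimizers in the infinite Wasserstein distance are unique up to translation and are never fractal in this range. The restrictions $a\le4$ and $d\ge2$ cannot be relaxed.

*Keywords:* interaction energy, particle systems, stability, radial symmetry, mean-field limit

## 1. Introduction

A basic model for swarming and self-assembly moves particles $X=(x_1,\dots,x_N)$ according to

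$$\dot x_i=F_i(X):=-\frac1N\sum_{j\ne i}\nabla W(x_i-x_j).\tag{1.1}$$

This is a gradient flow of the discrete energy $E_N$, whose continuum counterpart $E$ acts on probability measures:

$$E_N[X]=\frac1{2N^2}\sum_{i\ne j}W(x_i-x_j),\qquad E[\rho]=\frac12\iint W(x-y)\,d\rho(x)\,d\rho(y).$$

We study the power laws $W=W_a-W_b$, where $W_\nu=|x|^\nu/\nu$ and $W_0=\ln|x|$. Except in Section 7, we assume

$$d\ge2,\qquad -d<b<2\le a\le4.\tag{H}$$

In this range $E$ is strictly convex along linear interpolations that fix the center of mass [13, 7]. It therefore has a unique centered minimizer $\rho_*$, the *ground state*. Depending on the exponents, $\rho_*$ can be a bounded density, an unbounded density, or the uniform measure on a sphere [7, 9, 18].

Much of what is conjectured about such minimizers comes from running (1.1) for a long time [1, 10]. Convexity does not justify this procedure. The energy $E_N$ is not convex, and it has many critical points far from $\rho_*$, for instance configurations on a line. The available convergence theorems concern global minimizers of $E_N$ [4, 5, 17, 19], which a gradient flow need not find.

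There is a similar gap at the continuum level. Carrillo and Shu [7] proved that under (H) every compactly supported $d_\infty$-local minimizer is radial. For $d\ge2$ they obtained uniqueness when $a=2$ and $2-d\le b<4-d$, and they asked whether local minimizers of weakly singular potentials can be fractal. Davies, Lim and McCann [8] classified the local minimizers on the segment $b=2<a<4$.

Our main result, Theorem 5.1, says that for large $N$ the energy $E_N$ has no stable equilibrium away from the ground state. The same holds for configurations that are only approximately stationary and stable. Theorem 6.1 deduces that, for almost all centered initial data, the empirical measures $\rho_X=\frac1N\sum\delta_{x_i}$ satisfy

$$\lim_{N\to\infty}\ \lim_{t\to\infty}\ \rho_{X(t)}=\rho_*.$$

No symmetry, energy bound or closeness to $\rho_*$ is assumed.

The core of the paper is the classification of stable steady states in Sections 3 and 4. Theorem 4.1 shows that $\rho_*$ is the only one and that its support is a ball, an annulus or a sphere. This gives uniqueness of $d_\infty$-local minimizers, and a negative answer to the fractal question, throughout (H). Section 7 shows that the main result fails for every $a>4$ when $b$ is close to $2$, and that it fails in dimension one.

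The proof has three ingredients.

First, we test stability against shear waves. The usual test, the trace of the Hessian [1], gives information only for $b>2-d$. Shear waves give a bound for every $b>-d$, both for particles and for measures.

Second, we combine rotations with convexity to obtain radial symmetry. This idea is due to [7]. There, steady states are assumed to have compact support and a potential with continuous Hessian. Neither is known in advance for limits of particle systems, and we remove both assumptions.

Third, we rule out concentric components by showing that the Laplacian of the potential has no local minimum between them. This replaces the condition $\Delta^2W<0$ of [7], which fails for $a=4$ and for $b>4-d$, among other cases. We use a comparison of hypergeometric coefficients related to one of Frank and Matzke [9].

Passing stability to a mean-field limit has precedents. Rodiac [15] does so for Ginzburg–Landau vortices. Rosenzweig, Slepčev and Wang [16] use the trace test to show that limits of particle local minimizers of kernel discrepancies are critical points. Here we identify the limit as the minimizer.

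We do not obtain a rate in $N$, and we do not treat the opposite order of limits, namely the long-time behavior of the aggregation PDE. The fractal question outside (H) is not settled here.

## 2. Preliminaries & stability

We write $d_p$ for the Wasserstein distances and $\hat f(k)=\int fe^{-ik\cdot x}dx$. For a symmetric matrix $Q$ we put $Q[v,w]=v\cdot Qw$ and $Q[v]=Q[v,v]$. Throughout, $z=x-y$. Given $\rho$, we set

$$V=W*\rho,\qquad K=\operatorname{supp}\rho,\qquad \langle f\rangle=\iint f(x-y)\,d\rho(x)\,d\rho(y),\qquad M_\nu=\langle|z|^\nu\rangle .$$

Finite energy implies $M_a+M_b<\infty$. We use the following known facts; see [3, 13], [7, Theorem 5.3] and [18, Proposition 2.1].

**Proposition 2.1.** *$E$ has a unique centered minimizer $\rho_*$, and it is compactly supported. If $\rho_0\neq\rho_1$ are compactly supported probability measures with finite energy and the same center of mass, then $E[\rho_1-\rho_0]>0$.*

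Let $C^1_b$ denote the bounded $C^1$ maps with bounded derivative.

**Definition 2.2.** A *stable steady state* is a nonatomic probability measure $\rho$ of finite energy such that, for every vector field $\xi\in C_b^1$,

$$\iint\nabla W(z)\cdot(\xi(x)-\xi(y))\,d\rho\,d\rho=0,\qquad \iint D^2W(z)[\xi(x)-\xi(y)]\,d\rho\,d\rho\ge0.\tag{2.1}$$

Both integrands are bounded by $C(|z|^b+|z|^{a-2}+|z|^{a-1})$. We translate stable steady states so that their center of mass is zero.

**Lemma 2.3.** *Every $d_\infty$-local minimizer of finite energy is a stable steady state. In particular, $\rho_*$ is one.*

*Proof.* If $b\le0$, finite energy excludes atoms. If $b>0$, spread an atom uniformly over a sphere of small radius $r$ around it. Its self-energy decreases by at least $cr^b$. Since $-W_b$ is superharmonic, its interaction with the remaining mass increases by at most $Cr^2$. So there are no atoms.

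For $\xi\in C^1_b$ and small $\epsilon$, the map $x\mapsto x+\epsilon\xi(x)$ changes distances by a factor between $1/2$ and $2$. By dominated convergence, the energy of the image of $\rho$ is $C^2$ in $\epsilon$. Its first two derivatives at $0$ give (2.1). ∎

Put $G_\gamma(z)=e^{-\gamma|z|^2}$, $\alpha=1-b/2>0$ and $c_b=1/(2\Gamma(\alpha))$. Then

$$-\nabla W_b=c_b\int_0^\infty\nabla G_\gamma\,\gamma^{\alpha-2}d\gamma,\qquad -D^2W_b=c_b\int_0^\infty D^2G_\gamma\,\gamma^{\alpha-2}d\gamma.\tag{2.2}$$

The integrals of the absolute values are bounded by $C|z|^{b-1}$ and $C|z|^{b-2}$. For a kernel $J$ and a finite vector measure $\zeta$, define

$$B_J[\zeta]=-\iint D^2J(x-y)[d\zeta(x),d\zeta(y)].$$

We have $B_{G_\gamma}[\zeta]=(2\pi)^{-d}\int\hat G_\gamma|k\cdot\hat\zeta|^2dk\ge0$, with equality only if $\operatorname{div}\zeta=0$.

**Lemma 2.4.** *Let $\rho$ be centered with $M_a<\infty$, let $A$ be a matrix, and let $\zeta=Ax\,\rho$. Then $B_{W_a}[\zeta]\ge0$.*

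*Proof.* The measure $\zeta$ has total mass zero, which settles $a=2$. For $2<a<4$,

$$D^2W_a=c\int_0^\infty(D^2G_\gamma+2\gamma I)\,\gamma^{-1-a/2}d\gamma$$

with $c>0$, and the integral of the absolute value is at most $C|z|^{a-2}$. The term $2\gamma I$ does not contribute to $B$, so the claim follows from Fubini's theorem. The case $a=4$ follows by letting $a\uparrow4$. ∎

## 3. Radial symmetry of stable steady states

**Theorem 3.1.** *Every stable steady state is radially symmetric.*

We first test stability with plane waves. Let $\psi\in C^1_b$ be scalar and let $e,k\in\mathbb R^d$. Adding the inequalities (2.1) for $\xi=\psi e\cos(k\cdot x)$ and $\xi=\psi e\sin(k\cdot x)$ gives

$$\iint D^2W(z)[e]\,\big(\psi(x)^2+\psi(y)^2-2\psi(x)\psi(y)\cos(k\cdot z)\big)\,d\rho\,d\rho\ge0.\tag{3.1}$$

**Lemma 3.2.** *For $\beta>0$ let*

$$\kappa_{\nu,\beta}(z)=|z|^{\nu-2}\Big((\nu+d-2)(1-G_\beta(z))+2\beta|z|^2G_\beta(z)\Big).$$

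*A stable steady state satisfies $\langle\kappa_{b,\beta}\rangle\le\langle\kappa_{a,\beta}\rangle\le CM_{a-2}$, with $C$ independent of $\beta$.*

*Proof.* Take $\psi=1$ in (3.1), sum over an orthonormal basis of $k^\perp$, and integrate against $|k|^2\hat G_\beta(k)\,dk$. The inverse Fourier transform of $(|k|^2I-k\otimes k)\hat G_\beta$ is $D^2G_\beta-\Delta G_\beta I=2\beta(d-1)\Psi$, where

$$\Psi(z)=G_\beta(z)\Big(I-\frac{2\beta}{d-1}\big(|z|^2I-z\otimes z\big)\Big).$$

We obtain $\langle D^2W:(I-\Psi)\rangle\ge0$. Since $D^2W_\nu=|z|^{\nu-2}I+(\nu-2)|z|^{\nu-4}z\otimes z$, we have $D^2W_\nu:(I-\Psi)=\kappa_{\nu,\beta}$. ∎

Next let $A$ be skew-symmetric and put $\zeta=Ax\,\rho$. A radial kernel $J$ satisfies $\nabla J(z)\cdot Az=0$. Differentiating in the direction $Ax$ gives

$$D^2J(z)[Ax,Ay]=D^2J(z)[Ax]+\nabla J(z)\cdot A^2x.\tag{3.2}$$

We will prove that $\operatorname{div}\zeta=0$ for every such $A$. This means that $\rho$ is invariant under $SO(d)$, hence radial since $d\ge2$. We use the notation $\phi=\Delta W_a*\rho$, which is a positive continuous function.

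### 3.1. Weakly singular repulsion

For $b>2-d$ we put

$$U=(b+d-2)\,|\cdot|^{b-2}*\rho,\qquad u=\phi-U,$$

so that $\Delta V=u$ in the sense of distributions.

**Lemma 3.3.** *Let $b>2-d$ and let $\rho$ be a stable steady state. Then $K$ is compact, $U$ is bounded and $V\in C^1(\mathbb R^d)$. On $K$ we have $\nabla V=0$ and $u\ge0$. The matrix $\mathcal H=D^2W*\rho$ is positive semidefinite $\rho$-a.e.*

*Proof.* Letting $\beta\to\infty$ in Lemma 3.2 gives $M_{b-2}<\infty$. The integrals defining $\nabla W*\rho$ and $\mathcal H$ therefore converge absolutely in $L^1(\rho)$, and (2.1) gives $\nabla W*\rho=0$ $\rho$-a.e.

Integrate (3.1) against $\hat G_\beta(k)\,dk$ and let $\beta\to\infty$. Since $\rho$ has no atoms, we get $\int\psi^2\mathcal H[e]\,d\rho\ge0$. Thus $\mathcal H\ge0$ $\rho$-a.e. Taking the trace gives $U\le\phi$ $\rho$-a.e., and hence on all of $K$, because $U$ is lower semicontinuous.

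By convexity of $W_a$ and Jensen's inequality, $x\cdot(\nabla W_a*\rho)(x)\ge(|x|^a-C)/a$. Also $|z|^{b-1}\le|z|^{b-2}+|z|^{b_+/2}$. So for $\rho$-a.e. $x$, the equation $\nabla W*\rho=0$ and the bound $U\le\phi$ imply

$$|x|^a\le C+C|x|\big(1+|x|^{a-2}+|x|^{b_+/2}\big).$$

Hence $K$ is compact.

If $x'$ is a point of $K$ nearest to $x$, then

$$|x'-y|\le2|x-y|\qquad\text{for all }y\in K.\tag{3.3}$$

Thus $U(x)\le2^{2-b}U(x')$, and $U$ is bounded. It follows that $\int_{|z|<\epsilon}|z|^{b-1}d\rho(y)\le C\epsilon$ uniformly in $x$. So $V\in C^1$, and $\nabla V=0$ on all of $K$. ∎

*Proof of Theorem 3.1 for $b>2-d$.* Integrate (3.2) with $J=W$. By (2.2) and Lemma 3.3,

$$B_{W_a}[\zeta]+c_b\int_0^\infty B_{G_\gamma}[\zeta]\,\gamma^{\alpha-2}d\gamma=-\int\mathcal H[Ax]\,d\rho\le0.$$

By Lemma 2.4, $B_{G_\gamma}[\zeta]=0$ for a.e. $\gamma$. Hence $\operatorname{div}\zeta=0$. ∎

### 3.2. Newtonian or stronger repulsion

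Now let $b\le2-d$ and put $s=(b+d)/2\in(0,1]$. Then $\alpha\ge1$ and

$$\int_0^\infty\hat G_\gamma(k)\,\gamma^{\alpha-2}d\gamma=c|k|^{-2s}.\tag{3.4}$$

For $T\ge1$ define

$$J_T=c_b\int_T^\infty G_\gamma\,\gamma^{\alpha-2}d\gamma,\qquad W^T=W-J_T,\qquad V^T=W^T*\rho.$$

By (2.2), $W^T$ extends to a $C^2$ function. Moreover $J_T\in L^1$, $0\le\hat J_T\le C(1+|k|)^{-2s}$, and $\hat J_T\to0$ as $T\to\infty$.

**Lemma 3.4.** *Let $b\le2-d$ and let $\rho$ be a stable steady state. Then $\rho\in H^{1-s}(\mathbb R^d)$, $V^T\to V$ in $H^{1+s}_{\rm loc}$, and $\rho\nabla V=0$ a.e.*

*Proof.* Evaluating the Gamma integrals gives

$$\kappa_{b,\beta}=c_b\int_0^\infty\Big(\gamma^{\alpha-1}-(\gamma-\beta)^{\alpha-1}\mathbf 1_{\gamma>\beta}\Big)(-\Delta G_\gamma)\,\frac{d\gamma}\gamma .$$

The integral of the absolute value is at most $C\beta|z|^b$, so Fubini's theorem applies. The bracket is non-negative, and each $-\Delta G_\gamma$ has non-negative Fourier transform. Lemma 3.2 therefore yields

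$$\int_0^\beta\gamma^{\alpha-2}\int|k|^2\,\hat G_\gamma\,|\hat\rho|^2\,dk\,d\gamma\le C.$$

Let $\beta\to\infty$. By (3.4), $\int|k|^{2-2s}|\hat\rho|^2dk<\infty$. Since $|\hat\rho|\le1$, we get $\rho\in H^{1-s}$.

It follows that $J_T*\rho\to0$ in $H^{1+s}$, while $V^T\in C^2$. Finally, for $\xi\in C^1_c$,

$$\int\xi\cdot\nabla V^T\,d\rho=\frac12\iint\nabla W^T(z)\cdot(\xi(x)-\xi(y))\,d\rho\,d\rho .$$

The right side tends to $0$ by (2.1) and dominated convergence. ∎

**Lemma 3.5.** *Let $0<s\le1$, $f\in H^s$ and $g\in H^{1-s}$, with $fg=0$ a.e. Then the duality pairing $(\partial_jf,g)$ vanishes.*

*Proof.* Write $\Delta_hf=f(\cdot+he_j)-f$. Then

$$(\partial_jf,g)=\lim_{h\to0}\frac1h\int f(x+he_j)\,g(x)\,dx.$$

At almost every point where this integrand is nonzero, $f(x)=0$ and $g(x+he_j)=0$. So the integral is bounded in absolute value by $\|\Delta_hf\|_2\|\Delta_hg\|_2=O(|h|^s)\,o(|h|^{1-s})$. ∎

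*Proof of Theorem 3.1 for $b\le2-d$.* Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_R$ and supported in $B_{2R}$, with $|\nabla\chi|\le2/R$. Integrate (3.2) with $J=W^T$ against $\chi(x)^2\,d\rho\,d\rho$:

$$\iint\chi(x)^2D^2W^T(z)[Ax,Ay]\,d\rho\,d\rho=\int\chi^2\big(D^2V^T[Ax]+\nabla V^T\cdot A^2x\big)\,d\rho.$$

The right side tends to $0$ as $T\to\infty$, by Lemma 3.4 and by Lemma 3.5 applied to localized derivatives of $V$.

In the repulsive part of the left side, symmetrize using

$$\tfrac12\big(\chi(x)^2+\chi(y)^2\big)=\chi(x)\chi(y)+\tfrac12\big(\chi(x)-\chi(y)\big)^2.$$

The first term contributes $-c_b\int_0^TB_{G_\gamma}[\chi\zeta]\,\gamma^{\alpha-2}d\gamma$.

Where the second term is nonzero, $\max(|x|,|y|)\ge R$ and $|x|,|y|\le2R+|z|$. Hence $|x||y|(\chi(x)-\chi(y))^2\le C|z|^2$ there. Letting $T\to\infty$, we obtain

$$c_b\int_0^1B_{G_\gamma}[\chi\zeta]\,\gamma^{\alpha-2}d\gamma\le\iint\chi(x)^2D^2W_a[Ax,Ay]\,d\rho\,d\rho+C\iint_{\max(|x|,|y|)\ge R}|z|^b\,d\rho\,d\rho.$$

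As $R\to\infty$, the right side tends to $-B_{W_a}[\zeta]\le0$. Fatou's lemma gives $B_{G_\gamma}[\zeta]=0$ for a.e. $\gamma<1$, so $\operatorname{div}\zeta=0$. ∎

## 4. From radial symmetry to uniqueness

**Theorem 4.1.** *Up to translation, $\rho_*$ is the only stable steady state, and the only $d_\infty$-local minimizer of finite energy. Its support is $\{r_1\le|x|\le r_2\}$ for some $0\le r_1\le r_2$ with $r_2>0$.*

The delicate range is $2-d<b<4-d$, where $\Delta^2W$ may change sign. It is handled by the following lemma.

**Lemma 4.2.** *Let $2-d<b<4-d$, and let $\rho$ be a radial, compactly supported probability measure with no atom at $0$. Regard $u$ as a function of $t=|x|^2$. If the sphere $|x|^2=t>0$ does not meet $K$ and $u_t(t)=0$, then $u_{tt}(t)<0$.*

*Proof.* Put $p=a/2-1\in[0,1]$, and note that $\alpha>d/2-1$. Let $S_\nu(t,\tau)$ be the mean of $|x-y|^{2\nu}$ over $|y|^2=\tau$, where $|x|^2=t$. It is symmetric in $(t,\tau)$. For $t<\tau$ it is given by the classical expansion (see [9, Section 3])

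$$S_\nu(t,\tau)=\tau^\nu f_\nu(t/\tau),\qquad f_\nu(w)=\sum_{j\ge0}f_{\nu,j}w^j,\qquad f_{\nu,j}=\frac{(-\nu)_j\,(1-\nu-d/2)_j}{(d/2)_j\,j!}.$$

After rescaling we may take $t=1$. Then $-u$ is a positive multiple of $\int(S_{-\alpha}-\lambda S_p)(t,|y|^2)\,d\rho(y)$ for some $\lambda>0$. It suffices to find a constant $\Lambda$ such that, at $t=1$,

$$\mathcal D(\tau):=(\partial_t^2-\Lambda\partial_t)(S_{-\alpha}-\lambda S_p)>0\qquad\text{for all }\tau>0,\ \tau\ne1.\tag{4.1}$$

All $f_{-\alpha,j}$ are positive. Hence $\partial_t^2S_{-\alpha}>0$ on both sides of $\tau=1$, and $\partial_tS_{-\alpha}<0$ for $\tau<1$.

**STEP 1: $p=0$ or $p\ge2-d/2$.** Here $\Delta|x|^{2p}$ is superharmonic, so $\Delta_xS_p$ is a nonincreasing function of $|x|$. The derivative $\partial_tS_p$ equals $1/(2d)$ times the average of $\Delta_xS_p$ over the ball of radius $\sqrt t$. So $\partial_t^2S_p\le0$, and $\Lambda=0$ works.

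**STEP 2: $0<p<2-d/2$, and $\tau>1$.** Now all $f_{p,j}$ are positive too. The ratio $f_{-\alpha,j}/f_{p,j}$ is strictly increasing for $j\ge1$, because

$$\frac{(j+\alpha)(j+\alpha+1-d/2)}{(j-p)(j+1-p-d/2)}>1.$$

For $\nu\in\{-\alpha,p\}$ and $0<w<1$, let $m_\nu(w)=wf_\nu''(w)/f_\nu'(w)$. This is the mean of $j-1$ for the weights $jf_{\nu,j}w^j$. Therefore $m_p$ is positive and increasing, and $m_{-\alpha}>m_p$.

For $\tau=1/w$ put

$$P=\partial_tS_{-\alpha}=w^{1+\alpha}f'_{-\alpha}(w),\qquad Q=\lambda\partial_tS_p=\lambda w^{1-p}f_p'(w).$$

The ratio $P/Q$ increases with $w$, since $w\,\partial_w\ln(P/Q)=\alpha+p+m_{-\alpha}-m_p>0$. It tends to $0$ as $w\to0$. It tends to $\infty$ as $w\to1$, because $f_{\nu,j}\sim c\,j^{-2\nu-d}$ gives $f'_{-\alpha}(1)=\infty$ and $f_p'(1)<\infty$.

Let $w_0$ be the point where $P=Q$, and choose $\Lambda=m_p(w_0)$. Then

$$\mathcal D(1/w)=(m_{-\alpha}-\Lambda)P-(m_p-\Lambda)Q=(m_{-\alpha}-m_p)P+(m_p-\Lambda)(P-Q)>0,$$

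because $m_p-\Lambda$ and $P-Q$ both have the sign of $w-w_0$.

**STEP 3: the same $p$ and $\Lambda$, and $\tau=w<1$.** At $t=1$,

$$\partial_t^2-\Lambda\partial_t=\tfrac14\Delta_x-(\Lambda+\tfrac d2)\,\partial_t.$$

Since $\Delta_xS_\nu=2\nu(2\nu+d-2)S_{\nu-1}$ and $S_{\nu-1}(1,w)=w^{\nu-1}S_{\nu-1}(1,1/w)$, we have

$$\tfrac14\Delta_xS_{-\alpha}(1,w)=w^{-\alpha-1}(m_{-\alpha}+\tfrac d2)P,\qquad \tfrac\lambda4\Delta_xS_p(1,w)=w^{p-1}(m_p+\tfrac d2)Q.$$

The quotient $f_p(w)/(1+w)^p$ is the mean over $\theta\in S^{d-1}$ of $(1-\omega\theta_1)^p$, where $\omega=2\sqrt w/(1+w)$. This mean is even and concave in $\omega$, and $\omega$ increases with $w$. The quotient is therefore nonincreasing, which means $(1+w)f_p'\le pf_p$. Consequently

$$\lambda\partial_tS_p(1,w)=\lambda(pf_p-wf_p')\ge\lambda f_p'=w^{p-1}Q.$$

Using also $\partial_tS_{-\alpha}(1,w)<0$, we find

$$\mathcal D(w)\ge w^{-\alpha-1}(m_{-\alpha}+\tfrac d2)P-w^{p-1}(m_p-\Lambda)Q\ge w^{p-1}\mathcal D(1/w)>0.$$

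This proves (4.1). ∎

*Proof of Theorem 4.1.* Let $\rho$ be a stable steady state. It is radial by Theorem 3.1, and we regard $V$ and $u$ as functions of $r=|x|$. We show that $K=\{r_1\le|x|\le r_2\}$ is compact and that $V$ is constant and minimal on it.

When $b>2-d$, let $r_1$ and $r_2$ be the smallest and largest radii in $K$. Lemma 3.3 gives

$$r^{d-1}V'(r)=\int_0^ru(\varrho)\,\varrho^{d-1}d\varrho,\qquad V'=0\ \text{ and }\ u\ge0\ \text{ on }K.\tag{4.2}$$

**Case 1: $b\ge4-d$.** The function $u$ is radial and subharmonic, hence nondecreasing. For $r>r_1$ the measure $\Delta u$ gives positive mass to $B_r$, so $u(r)>u(r_1)\ge0$. By (4.2), $V'>0$ for $r>r_1$. Thus $K$ is a single sphere.

On $[0,r_1]$ the function $u$ is nondecreasing and its integral in (4.2) over this interval vanishes. So $V'\le0$ there.

**Case 2: $2-d<b<4-d$.** Consider a maximal open interval of radii missing $K$. By (3.3) and dominated convergence, $u$ is continuous up to any endpoint that lies in $K$. By Lemma 4.2, $u$ has no local minimum inside the interval.

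If both endpoints lie in $K$, it follows that $u>0$ in between. This contradicts $V'=0$ at both ends. Hence $K=\{r_1\le|x|\le r_2\}$, and $V$ is constant on $K$.

On $(r_2,\infty)$ the same argument gives $u>0$, since $u$ is positive for large $r$. So $V'>0$ there.

Finally, if $u(r)\ge0$ for some $r\in(0,r_1)$, then $u>0$ on $(r,r_1)$. Thus $r^{d-1}V'$ first decreases and then increases on $[0,r_1]$. It vanishes at both ends, so $V'\le0$ on this interval.

**Case 3: $b\le2-d$.** By (2.2) and (3.4), $\Delta V=\phi-c(-\Delta)^{1-s}\rho$ with $c>0$. We claim that

$$\Delta V\ge\phi\,\mathbf 1_{\{\rho=0\}}.\tag{4.3}$$

Let $0\le\eta\in C_c^\infty$ and $\psi_\epsilon=(1-\rho/\epsilon)_+$. The function $\eta(1-\psi_\epsilon)$ belongs to $H^{1-s}$ and vanishes where $\rho=0$. By Lemmas 3.4 and 3.5,

$$(\Delta V,\eta)=(\Delta V,\eta\psi_\epsilon)=\int\phi\,\eta\,\psi_\epsilon\,dx-c\,\big((-\Delta)^{1-s}\rho,\ \eta\psi_\epsilon\big).$$

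The last pairing is at most $C\epsilon$. For $s=1$ this follows from $\rho\psi_\epsilon\le\epsilon$. For $s<1$ we use the usual proof of Kato's inequality. The function $\Phi(v)=\int_0^v(1-v'/\epsilon)_+dv'$ is concave, so

$$(\rho(x)-\rho(y))\big(\eta\psi_\epsilon(x)-\eta\psi_\epsilon(y)\big)\le\big(\Phi(\rho(x))-\Phi(\rho(y))\big)(\eta(x)-\eta(y)).$$

Integrating against $|z|^{-d-2(1-s)}$ bounds the pairing by $\int\Phi(\rho)(-\Delta)^{1-s}\eta\,dx$. This is at most $C\epsilon$, since $0\le\Phi\le\epsilon$. Letting $\epsilon\to0$ proves (4.3).

So $\Delta V$ is a non-negative measure. The function $n(r)=\Delta V(B_r)$ is nondecreasing and equals $|S^{d-1}|r^{d-1}V'(r)$ for a.e. $r$. Let $r_2=\sup\{r\ge0:n(r)=0\}$, which is finite because $V\to\infty$ at infinity.

Then $V$ is a.e. constant in $B_{r_2}$ and increasing outside. Since $\rho\nabla V=0$, the density vanishes a.e. outside $B_{r_2}$. By (4.3), it is positive a.e. inside.

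**Conclusion.** In Cases 1 and 2, $V$ is continuous and attains its minimum at every point of $K$. In Case 3 the same minimality holds a.e., and $\rho_*\in L^2$ by Lemmas 2.3 and 3.4. In every case $\int V\,d(\rho_*-\rho)\ge0$, and therefore

$$0\ge E[\rho_*]-E[\rho]=\int V\,d(\rho_*-\rho)+E[\rho_*-\rho]\ge E[\rho_*-\rho].$$

Proposition 2.1 gives $\rho=\rho_*$. The statement about local minimizers follows from Lemma 2.3. ∎

## 5. Stable particle configurations are close to the ground state

We call a configuration $X$ of $N$ distinct points *$\delta$-stable* if

$$\frac1N\sum_i|F_i(X)|^2\le\delta^2$$

and all eigenvalues of the symmetric matrix $DF(X)$ are at most $\delta$. The $0$-stable configurations are the critical points of $E_N$ with positive semidefinite Hessian. They include all local minimizers with distinct points.

**Theorem 5.1.** *Assume (H). For every $\epsilon>0$ there are $\delta>0$ and $N_0$ such that every centered $\delta$-stable configuration of $N\ge N_0$ particles satisfies*

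$$d_2(\rho_X,\rho_*)+\big|E_N[X]-E[\rho_*]\big|<\epsilon.$$

*Proof.* It suffices to prove convergence along a subsequence of any sequence of centered $\delta$-stable configurations with $N\to\infty$ and $1\ge\delta\to0$. For such configurations we write $\langle f\rangle=N^{-2}\sum_{i\ne j}f(x_i-x_j)$ and $M_\nu=\langle|z|^\nu\rangle$.

**STEP 1: uniform bounds.** Apply the eigenvalue condition to $(\xi_i-\bar\xi)_i$, where $\bar\xi$ is the mean of the $\xi_i$. This gives

$$\sum_{i\ne j}D^2(W+\delta W_2)(x_i-x_j)[\xi_i-\xi_j]\ge0\qquad\text{for all }\xi_1,\dots,\xi_N\in\mathbb R^d.\tag{5.1}$$

The proof of Lemma 3.2 then yields $\langle\kappa_{b,\beta}\rangle\le\langle\kappa_{a,\beta}\rangle+\delta\langle\kappa_{2,\beta}\rangle$. For $0<h<1$,

$$\int_0^\infty\kappa_{\nu,\beta}(z)\,\beta^{-1-h}d\beta=\frac{\Gamma(1-h)}h\,(\nu+d-2+2h)\,|z|^{\nu-2+2h}.$$

Choose $h$ with $\max(0,2-d-b)<2h<\min(2,2-b)$. Put $\sigma=b-2+2h$, so that $-d<\sigma<\min(b,0)$. We obtain

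$$(\sigma+d)M_\sigma\le C\big(M_{a-2+2h}+M_{2h}\big).\tag{5.2}$$

On the other hand, $\frac1N\sum F_i\cdot x_i=\frac12(M_b-M_a)$ and $\frac1N\sum|x_i|^2=\frac12M_2$. Hence

$$|M_a-M_b|\le C\delta M_2^{1/2}.\tag{5.3}$$

We also have $M_b\le M_\sigma+M_{b_+}$, and $M_\nu\le M_a^{\nu/a}$ for $0\le\nu\le a$. Combining these inequalities gives $M_a\le C(1+M_a)^\vartheta$ for some $\vartheta<1$. Thus

$$M_a+M_\sigma\le C.\tag{5.4}$$

**STEP 2: passage to the limit.** By Jensen's inequality, $\int|x|^ad\rho_X\le M_a$. Along a subsequence, $\rho_X$ therefore converges weakly to a centered probability measure $\rho$. The measures $N^{-2}\sum_{i\ne j}\delta_{(x_i,x_j)}$ converge to $\rho\otimes\rho$.

Testing with truncations of $|z|^a+|z|^\sigma$ shows that (5.4) holds for $\rho$. Since $\sigma<\min(b,0)$, the measure $\rho$ is nonatomic and has finite energy.

Consider a function of $(x,y)$ that is continuous off the diagonal, and is uniformly $o(|z|^\sigma)$ as $z\to0$ and $o(|z|^a)$ as $|z|\to\infty$. By (5.4) it is uniformly integrable, so its integrals converge. This applies to both integrands in (2.1).

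The discrete first variation is $-\frac2N\sum F_i\cdot\xi(x_i)=O(\delta)$. The discrete second variation is at least $-C\delta$ by (5.1). So $\rho$ is a stable steady state, and $\rho=\rho_*$ by Theorem 4.1.

**STEP 3: convergence of the energy.** Uniform integrability also shows that $M_b$ and $\langle W_b\rangle$ converge to their values at $\rho_*$. Minimality under dilations gives $M_a=M_b$ for $\rho_*$. By (5.3), $M_a$ converges as well, and hence $E_N[X]\to E[\rho_*]$.

Finally, $M_2$ converges: we have just shown this for $a=2$, and it follows from (5.4) for $a>2$. Weak convergence together with convergence of second moments is convergence in $d_2$. ∎

## 6. Long-time behavior of the particle system

**Theorem 6.1.** *Assume (H). Every solution of (1.1) starting from distinct points is global and converges to an equilibrium $X_\infty$ with distinct points. There is a Lebesgue null set $Z_N\subset\mathbb R^{dN}$ such that $X_\infty$ is $0$-stable whenever $X(0)\notin Z_N$. Consequently, if $\bar x$ denotes the conserved center of mass,*

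$$\lim_{N\to\infty}\ \sup_{X(0)\notin Z_N}\Big(d_2\big(\rho_{X_\infty},\rho_*(\cdot-\bar x)\big)+\big|E_N[X_\infty]-E[\rho_*]\big|\Big)=0.$$

*Proof.* Fix $N$ and a solution on its maximal interval. In the first two steps, constants may depend on both.

**STEP 1: compactness.** The energy decreases, and $W$ is bounded below and coercive. So the trajectory is bounded.

For a set $S$ of $m\ge2$ particles, let $I_S=\sum_{i,j\in S}|x_i-x_j|^2$ and let $\ell$ be its diameter. We prove by downward induction on $m$ that $I_S$ stays bounded away from zero.

Suppose this is known for sets of $m+1$ particles; there is nothing to assume when $m=N$. If $\ell$ is small, all other particles are then at a distance bounded below from $S$. Their contribution to $\dot I_S$ is $O(\ell^2)$. Hence

$$\dot I_S\ge\frac{2m}N\sum_{i\ne j\in S}\big(|x_i-x_j|^b-|x_i-x_j|^a\big)-C\ell^2\ge c\ell^b-C\ell^2>0$$

for small $\ell$, since $b<2$. This closes the induction. The trajectory thus stays in a compact set of collision-free configurations, and is global.

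**STEP 2: convergence.** The energy $E_N$ is real analytic away from collisions. By Łojasiewicz's theorem [12], a precompact gradient trajectory of an analytic function converges to a critical point.

**STEP 3: avoidance of saddles.** We follow the argument of [14]. Let $\mathcal T$ be the time-one map, a local diffeomorphism. At an equilibrium that is not $0$-stable, $D\mathcal T$ has an eigenvalue larger than $1$. By the center-stable manifold theorem [20, Theorem III.7], this equilibrium has a neighborhood in which the points whose forward orbits never leave lie on a $C^1$ submanifold of positive codimension.

Countably many such neighborhoods cover all these equilibria. Any trajectory converging to one of them eventually lies on one of the corresponding submanifolds. Preimages of null sets under iterates of $\mathcal T$ are null. We let $Z_N$ be the union of these preimages and the collision set. The last assertion follows from Theorem 5.1. ∎

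## 7. Spurious equilibria for stronger attraction

We finish by showing that the hypotheses on $a$ and $d$ are needed. The construction perturbs the simplices with unequal masses that are known as local minimizers for $b\ge2$; see [11].

**Proposition 7.1.** *Let $d\ge2$ and $a>4$, or $d=1$ and $a>3$. There are $b_0<2$, $N_0$ and $c>0$ such that, for $b_0<b<2$ and $N\ge N_0$, the energy $E_N$ has a local minimizer with distinct points and $E_N[X]\ge\inf E+c$.*

*Proof.* Let $W^0=W_a-W_2$. Its minimum value $-\mu<0$ is attained exactly on $|z|=1$. Let $v_0,\dots,v_d$ be the vertices of a regular simplex with unit edges. The Hessian of $W^0*\sum m_l\delta_{v_l}$ at $v_k$ is

$$(a-2)\sum_{l\ne k}m_l\,(v_k-v_l)\otimes(v_k-v_l)-m_kI.$$

The smallest eigenvalue of $\sum_{l\neq k}(v_k-v_l)\otimes(v_k-v_l)$ is $1/2$ for $d\ge2$, and $1$ for $d=1$. These Hessians are therefore positive definite for equal masses. We fix unequal masses $m_k$, with sum $1$, for which this remains true.

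Let $\mathcal C$ be the set of probability measures giving mass $m_k$ to each ball $\overline B(v_k,r)$. For small $r$, the potential $W^0*\rho$ is strictly convex on these balls for every $\rho\in\mathcal C$.

A minimizer $\rho$ of the $W^0$-energy on $\mathcal C$ is concentrated, in each ball, on the minimum points of its potential. So $\rho=\sum m_k\delta_{v_k'}$, where $v_k'$ is the unique minimum point in the $k$-th ball. Comparison with $\sum m_k\delta_{v_k}$ shows that the $v_k'$ form a unit simplex. The minimal energy is $-\frac\mu2(1-\sum m_k^2)$, which is strictly larger than the value for equal masses.

Now minimize $E_N$ with $N_k$ particles in the $k$-th ball, where $N_k/N\to m_k$. As $b\uparrow2$, we have $W\to W^0$ locally uniformly. So any sequence of these minimizers with $b\uparrow2$ and $N\to\infty$ has a subsequence converging to a measure $\rho$ as above.

Each particle minimizes, over its ball, a function converging uniformly to $W^0*\rho$. Hence all particles in the $k$-th ball converge uniformly to $v_k'$. The rigid motion taking each $v_k'$ to $v_k$ eventually moves them into the interior of the balls, without changing the energy. The resulting configuration is an unconstrained local minimizer.

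Its points are distinct by the splitting argument in Lemma 2.3. Its energy converges to $-\frac\mu2(1-\sum m_k^2)$, whereas $\inf E$ is at most the energy of the simplex with equal masses. Since the sequence was arbitrary, the proposition follows. ∎
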